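\documentclass[leqno,notitlepage]{amsart}
\usepackage{amssymb}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\rk}{rk}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\RHom}{R\mathcal{H}om}
\newcommand{\md}[1]{\langle #1\rangle}
\theoremstyle{plain}
\newtheorem*{theorem}{Theorem}
\newtheorem*{proposition}{Proposition}
\newtheorem*{corollary}{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Lie algebras of physical states and K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
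\maketitle
\setcounter{section}{-1}
\tableofcontents

\section{Introduction}

\subsubsection{}
A simply laced Lie algebra can be built from an even lattice in two ways. One uses vertex operators and a sign cocycle $\epsilon$ \cite{FK,Seg}. The other realizes the lattice as a Grothendieck group and defines the bracket by extensions of objects. Ringel \cite{Rin} showed that the two constructions have the same structure constants for Dynkin quivers. Frenkel, Malkin and Vybornov \cite{FMV} proved this for affine quivers. There the objects attached to an imaginary root move in a one-parameter family, and they suggested that root spaces should be understood as cohomology of moduli. In the sequel \cite{FMV2} they related this circle of ideas to the algebras of BPS states of Harvey and Moore \cite{HM}.

In this paper we compare the two constructions for an indefinite lattice, where moduli of arbitrarily large dimension occur.

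\subsubsection{}\label{IntroHM}
Let $S$ be a complex projective K3 surface. Give $\Lambda=H^*(S,\Z)$ the form
\[
(a,b)=\int_S a_0b_4-a_2b_2+a_4b_0 ,
\]
so that the Mukai vectors $v(E)=\ch(E)\sqrt{\td_S}$ satisfy $(v(E),v(E'))=\chi(E,E')$. This is the negative of the usual Mukai pairing, and it has signature $(20,4)$. Put
\[
\hat\Lambda=\Lambda\oplus\Z k\oplus\Z l,\qquad (k,k)=(l,l)=0,\quad (k,l)=1 .
\]
Vertex operators attach to this lattice of rank $26$ the Lie algebra of physical states $\m=\bigoplus_{p\in\hat\Lambda}\m_p$ \cite{Fre,Bor86}. For the lattice $II_{25,1}$ the same construction gives the fake monster Lie algebra. We study the subalgebra
\[
\g=\bigoplus_{v\in\Lambda}\g_v,\qquad \g_v=\m_v .
\]
If $v\neq0$ and $(v,v)=2-2n$, then $\dim\g_v=p_{24}(n)$ by the no-ghost theorem, where $\sum p_{24}(n)q^n=\prod_{j>0}(1-q^j)^{-24}$.

If $v$ is primitive and algebraic, the moduli space $M_v$ of stable sheaves is smooth and projective of dimension $2n$, and $H^*(M_v)$ also has dimension $p_{24}(n)$ \cite{Got,Yos}. Harvey and Moore predicted from string duality that this is an isomorphism of algebras \cite[\S7.4.1]{HM}. Namely, the correspondences formed by short exact sequences, for sheaves of all ranks, should produce the algebra of BPS states of the heterotic string on a four-torus, with root lattice $\Lambda$. We prove this prediction, taking the heterotic algebra in its chiral form $\g$.

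\subsubsection{}\label{IntroProduct}
The first difficulty is to define the product, because an extension of stable sheaves may be unstable. We regard the points of $M_v$ as objects of the derived category, so that a shift turns $M_v$ into $M_{-v}$. Call a pair $(M_v,M_w)$ \emph{admissible} if
\[
\Ext^i(E',E)=0\quad\text{for all } E\in M_v,\ E'\in M_w,\ i\neq1,2 .
\]
For a common polarization and $v\neq\pm w$, this can always be arranged by choosing the order and the shifts (see \ref{Moduli}).

The lines in the spaces $\Ext^1(E',E)$ form a projective scheme $P$ over $M_v\times M_w$. It has a virtual class and carries a universal extension $\cG$. For $\xi\in H^*(M_v)$ and $\eta\in H^*(M_w)$ we ask for a class $\xi*\eta\in H^*(M_{v+w})$ such that
\begin{equation}\label{Product}
\int_{M_{v+w}}(\xi*\eta)\,\Phi(\cE)=\int_{[P]^{\vir}}\xi\,\eta\,\Phi(\cG).
\end{equation}
Here $\cE$ is the universal family, and $\Phi$ runs over those polynomials in the K\"unneth components of the Chern character which do not change when a family is twisted by a line bundle on its base. If all the extensions are stable, the solution is the push-forward along $P\to M_{v+w}$, as in \cite{HM}. In general the existence of a solution is part of our main result.

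\begin{theorem}
For every smooth moduli space $M_v$ as in \ref{Moduli} there is a canonical isomorphism $\Xi:\g_v\to H^*(M_v,\C)$, with the following properties.
\begin{enumerate}
\item[(a)] Let $(M_v,M_w)$ be admissible and let $M_{v+w}$ be a smooth moduli space. Then \eqref{Product} has a unique solution, the product $*$ is given by an algebraic correspondence, and
\[
\Xi[x,y]=\epsilon(v,w)\;\Xi x*\Xi y\qquad(x\in\g_v,\ y\in\g_w).
\]
\item[(b)] For $x\in\g_v$ and $y\in\g_{-v}$ one has
\[
[x,y]=\epsilon(v,-v)\Bigl(\int_{M_v}\Xi x\cup\Xi y\Bigr)\,v .
\]
\item[(c)] If $(v,v)<0$, then $\Xi$ carries the stabilizer $\mathfrak{so}_{25}\subset\mathfrak{so}(\hat\Lambda_\C)$ of $v$ onto the Looijenga--Lunts--Verbitsky algebra of $M_v$.
\end{enumerate}
\end{theorem}

The root space of a nonzero algebraic vector that is not primitive consists of classes of extensions between two smooth moduli spaces (see \ref{NonPrimitive}). The affine algebras of \cite{FMV} appear as the subalgebras attached to configurations of rational curves (see \ref{Affine}).

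\subsubsection{}
Several parts of this structure were known. Nakajima \cite{Nak97} and Grojnowski \cite{Groj} constructed the Heisenberg algebra acting on the cohomology of Hilbert schemes. Nakajima \cite{Nak03} and Yoshioka \cite{Yos10} obtained Kac--Moody actions from rigid sheaves. DeHority \cite{DeH} combined the two kinds of operators for sheaves of rank one. Oberdieck \cite{Ob1} expressed the Lie algebra of \cite{LL,Ver} through Nakajima operators.

For semistable sheaves of a fixed slope, Davison, Hennecart and Schlegel Mejia \cite{DHS} showed that BPS cohomology is the positive half of a generalized Kac--Moody algebra, generated by intersection cohomology. Hecke operators on BPS cohomology are studied in \cite{DHKSV}. The theorem above treats brackets between arbitrary ranks and slopes and identifies them with brackets of physical states. To our knowledge this identification is new.

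\subsubsection{}
The proof compares both sides inside a third Lie algebra. Let $V$ be the vertex algebra of the rank $24$ lattice $\Lambda$, let $D$ be its translation operator, and let $\bar V=V/DV$. Tautological integrals give a map $\tau:H^*(M_v)\to\bar V$ which turns extensions into brackets. This idea is due to Joyce \cite{Joy}, see also \cite{Gro}; we give the short direct argument in Section \ref{SecExt}.

In Section \ref{SecLC} we construct a homomorphism $\rho:\g\to\bar V$ by passing to the light-cone gauge. The method goes back to \cite{DDF,GGRT}, and \cite{DS} gives related formulas for brackets of physical states. The oscillator $k$ becomes the vacuum and the oscillator $l$ becomes minus the Virasoro vector. The key observation is that, for the Mukai vector of a point, the resulting states are exactly the classes of $H^4(S)$ and $H^0(S)$.

In Section \ref{SecModuli} we show that $\rho$ and $\tau$ have the same image. We treat the surface first, then Hilbert schemes by a theorem of Lehn, and then all moduli spaces by a theorem of Markman.

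\subsubsection{}
We close the introduction with two remarks on scope. Harvey and Moore define their heterotic product by scattering boosted states. We do not study that definition, and all our assertions concern $\g$. Also, when $v$ is not primitive one expects $\g_v$ to be canonically the BPS cohomology of the singular moduli space. We do not prove this.

\section{Lattices, vertex algebras, and physical states}

All vector spaces and cohomology groups are over $\C$.

\subsection{Lattice vertex algebra}

\subsubsection{}\label{LatticeVA}
Let $L$ be a nondegenerate even lattice. Fix a bimultiplicative function $\epsilon:L\times L\to\{\pm1\}$ with $\epsilon(a,a)=(-1)^{(a,a)/2}$. The Euler cocycle of a quiver is a function of this kind.

The operators $a_n$ ($a\in L_\C$, $n\in\Z$) satisfy $[a_m,b_n]=m(a,b)\delta_{m,-n}$. Let $F$ be the polynomial algebra in the $a_{-n}$, $n>0$. For $p\in L_\C$ let $V_p=Fe^p$ be the Fock module on which $a_0=(a,p)$. Put $a(z)=\sum a_nz^{-n-1}$. The space $V(L)=\bigoplus_{p\in L}V_p$ is a vertex algebra with vacuum $\mathbf 1=e^0$. Its fields $Y(x,z)=\sum x_{(n)}z^{-n-1}$ are given on $V_q$ by
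\begin{equation}\label{Fields}
\begin{gathered}
Y(e^p,z)=\epsilon(p,q)\,e^pz^{(p,q)}
\exp\Bigl(\sum_{n>0}\frac{p_{-n}}{n}z^n\Bigr)
\exp\Bigl(-\sum_{n>0}\frac{p_{n}}{n}z^{-n}\Bigr),\\
Y(a^1_{-n_1}\cdots a^r_{-n_r}e^p,z)=\;
:\prod_i\frac{\partial_z^{n_i-1}a^i(z)}{(n_i-1)!}\;Y(e^p,z): .
\end{gathered}
\end{equation}
If the sign $\epsilon(p,q)$ is omitted, these formulas make sense for all $p,q\in L_\C$ with $(p,q)\in\Z$, and they are equivariant under $O(L_\C)$.

\subsubsection{}
Let $\omega$ be the Virasoro vector, of central charge $\rk L$, and let $L_n$ be its modes. Eigenvalues of $L_0$ are called weights. Vectors killed by all $L_n$, $n>0$, are called primary. Put $D=L_{-1}$. Then $V(L)/DV(L)$ is a Lie algebra with bracket $[x,y]=x_{(0)}y$.

Let $(\cdot|\cdot)$ be the symmetric form for which distinct $V_p$ are orthogonal, $(e^p|e^p)=1$, and $a_n$ is adjoint to $a_{-n}$. Then $L_n$ is adjoint to $L_{-n}$.

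\subsection{Lie algebra based on the cocycle}

\subsubsection{}\label{Physical}
From now on $V=V(\Lambda)$, $\bar V=V/DV$ and $\hat V=V(\hat\Lambda)$. We extend $\epsilon$ from $\Lambda$ to $\hat\Lambda$ by $\epsilon(l,k)=-1$, all other new values on generators being $1$. Thus $\hat V=V\otimes V(\Z k\oplus\Z l)$.

For $p\in\hat\Lambda_\C$ let $\mathcal P_p\subset\hat V_p$ be the space of primary vectors of weight one. Let $\m_p$ be its quotient by the radical of $(\cdot|\cdot)$.

\begin{theorem}[\cite{GT,Fre,Bor86,Bor92}]
The operation $x_{(0)}y$ makes $\m=\bigoplus_{p\in\hat\Lambda}\m_p$ a Lie algebra, with $\m_0=\hat\Lambda_\C$ and $[\m_p,\m_{-p}]\subset\C p$. If $p\neq0$ and $(p,p)=2-2n$, then $\dim\m_p=p_{24}(n)$.
\end{theorem}

This is usually stated for Lorentzian lattices. The first sentence does not use the signature. The second follows from the Lorentzian case, because $O_{26}(\C)$ is transitive on nonzero vectors of a given norm.

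\subsubsection{}\label{DDF}
We recall the basis of Del Giudice, Di Vecchia and Fubini \cite{DDF}. Let $\gamma,q\in\hat\Lambda$ satisfy $(\gamma,\gamma)=0$, $(\gamma,q)=1$ and $(q,q)=2$. For $a\perp\gamma$ the vector $a_{-1}e^{m\gamma}$ lies in $\mathcal P_{m\gamma}$. Put $A^a_m=(a_{-1}e^{m\gamma})_{(0)}$.

\begin{proposition}
Let $a$ run over a basis of a complement to $\C\gamma$ in $\gamma^\perp$. The monomials in the $A^a_{-m}$, $m>0$, applied to $e^q$, form a basis of $\bigoplus_{n}\m_{q-n\gamma}$.
\end{proposition}

\begin{proof}
By \eqref{Fields}, $A^a_m(b_{-1}e^{n\gamma})=m(a,b)\gamma_{-1}e^{(m+n)\gamma}$ for $b\perp\gamma$. This lies in $D\hat V$ unless $m+n=0$. So $[A^a_m,A^b_n]=m(a,b)\delta_{m,-n}$ on the space in question. For $m>0$ we have $A^a_me^q=0$, since $\hat V_{q+m\gamma}$ has no vectors of weight one. Hence $e^q$ generates a Fock module on $24$ families of oscillators. By \ref{Physical} it has the dimension of the whole space in each degree.
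\end{proof}

\section{Light-cone homomorphism}\label{SecLC}

\subsection{Modes on the cylinder}

\subsubsection{}
For $x\in V$ of weight $\Delta$ put $o_n(x)=x_{(n+\Delta-1)}$, and extend linearly. Define numbers $c_n$ by $\exp(\sum_{n>0}c_nz^{n+1}\partial_z)z=e^z-1$, and put $R=\exp(\sum_{n>0}c_nL_n)$. The change of coordinate formula of Zhu and Huang \cite[\S4.2]{Zhu}, \cite[Lemma 6.5.6]{FBZ} reads
\begin{equation}\label{Huang}
R\,Y(x,t)\,R^{-1}=Y(e^{tL_0}Rx,\,e^t-1).
\end{equation}
It is the exponentiated commutator formula for the $L_n$, $n>0$. It applies here because the weights in each $V_v$ are bounded below.

Put $x\md n=o_n(Rx)$. If $x$ is primary then $x\md n=o_n(x)$. Since $c_2=-1/12$ and the central charge is $24$, we have $R\omega=\omega-\mathbf 1$. So
\[
\omega\md0=L_0-1,\qquad \omega\md n=L_n\quad(n\neq0).
\]

\subsubsection{}\label{Cylinder}
\begin{proposition}
Let $x,y\in V$.
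\begin{enumerate}
\item[(i)] $[x\md0,y\md n]=(x_{(0)}y)\md n$.
\item[(ii)] $\displaystyle\sum_{m\geq0}x\md{-m}y\md m+\sum_{m>0}y\md{-m}x\md m
=\Bigl(\Res_t\frac{e^t}{e^t-1}Y(x,t)y\Bigr)\md0$.
\item[(iii)] $x\md0=0$ if and only if $x\in DV$.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply \eqref{Huang} and substitute $z=e^t-1$. The right sides of (i) and (ii) become
\[
o_n\bigl(\Res_zY((1+z)^{L_0-1}Rx,z)Ry\bigr),\qquad
o_0\bigl(\Res_zz^{-1}Y((1+z)^{L_0}Rx,z)Ry\bigr).
\]
Both statements are now instances of the Borcherds identity.

Applying \eqref{Huang} to $\mathbf 1$ gives $RD=(L_{-1}+L_0)R$. The map $o_0$ kills the image of $L_{-1}+L_0$, so $(Dx)\md0=0$.

Conversely, let $x\md0=0$. We may assume $x\in V_v$. A nonzero vector $y'$ has a nonzero mode: if $\Delta$ is the lowest weight occurring in $y'$, then $o_{-\Delta}(y')\mathbf 1$ is the component of that weight. So (i) implies $x_{(0)}=0$. If $v\neq0$, the equality $0=[x,a_{-1}\mathbf 1]=-(a,v)x$ in $\bar V$ shows that $x\in DV$.

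Let $v=0$. For each component $x'$ of $x$ of weight $\Delta\geq2$, skew-symmetry gives $0=x'_{(0)}\omega=D\bigl((\Delta-1)x'+Dx''\bigr)$ for some $x''$. As $D$ is injective in positive weights on $V_0$, we get $x'\in DV$. The remaining part $c\mathbf 1+a_{-1}\mathbf 1$ of $x$ acts on $V_\beta$ by $c+(a,\beta)$, so it is zero.
\end{proof}

Thus $x\mapsto x\md0$ is a faithful representation of $\bar V$ on $V$.

\subsection{Action of $\g$ on $V$}

\subsubsection{}\label{Action}
For $\beta\in\Lambda_\C$ put $\hat\beta=\beta+l+(1-\frac12(\beta,\beta))k$. This vector has norm $2$, and $(\hat\beta,k)=1$. Let
\[
B_\beta=\bigoplus_{j\in\Z}F\otimes\C[k_{-1},k_{-2},\dots]\,e^{\hat\beta+jk},
\]
where $F$ is the oscillator algebra of $\Lambda$. Define $\pi:B_\beta\to V_\beta$ by $k_{-m}\mapsto0$ and $e^{\hat\beta+jk}\mapsto e^\beta$. On $B_\beta$ we have $k_0=1$, and $k_m=0$ for $m>0$. Consequently
\begin{equation}\label{PiForm}
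(\phi|\psi)=(\pi\phi|\pi\psi)\quad\text{for $\phi,\psi\in B_\beta$ of the same momentum.}
\end{equation}

Take $\gamma=k$ and $a^i\in\Lambda_\C$ in \ref{DDF}, and define $\iota:V_\beta\to B_\beta$ by
\[
\iota(a^1_{-m_1}\cdots a^r_{-m_r}e^\beta)=A^{a^1}_{-m_1}\cdots A^{a^r}_{-m_r}e^{\hat\beta}.
\]
If $f\in V_\beta$ has weight $\Delta$, then $\iota f$ is a primary vector of weight one and momentum $\beta+l+(1-\Delta)k$. By \eqref{Fields} we have $\pi A^a_m=a_m\pi$. Hence $\pi\iota$ is the identity and $\iota$ is an isometry.

By \ref{DDF}, $\iota$ identifies $V$ with $\bigoplus_{(p,k)=1}\m_p$. The latter space is a $\g$-module. So we obtain a representation $T$ of $\g$ on $V$. It preserves weights and is determined by
\begin{equation}\label{DefT}
(f'|T(x)f)=(\iota f'|x_{(0)}\iota f).
\end{equation}

\subsubsection{}\label{Massless}
\begin{proposition}
If $x\in V$ is primary of weight one, then $T(x)=x\md0$. If $\gamma\in\Lambda$ and $(\gamma,\gamma)=0$, then
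\[
T(k_{-1}e^\gamma)=e^\gamma\md0,\qquad T(l_{-1}e^\gamma)=-(L_{-2}e^\gamma)\md0 .
\]
Here and below $L_n$ refers to $V$.
\end{proposition}

\begin{proof}
Operators acting on the factor $V$ preserve $\bigoplus_{\beta\in\Lambda}B_\beta$ and commute with $\pi$. With \eqref{PiForm} and \eqref{DefT} this proves the first claim.

The vector $e^\gamma$ is primary of weight zero. Put $E_m=e^\gamma\md m$. For $b=k$ or $b=l$ we have $(b_{-1}e^\gamma)_{(0)}=\sum_mb_{-m}E_m$. For $b=k$ only the term $m=0$ contributes to \eqref{DefT}.

Let $\psi=\iota f$. For $m>0$ the vector $\psi$ is killed by the Virasoro operator $L_m+\sum_jk_{m-j}l_j$ of $\hat V$. The terms with $j<m$ kill $\psi$, and those with $j>m$ are killed by $\pi$. So
\[
\pi l_m\psi=-\omega\md m f\qquad(m\geq0),
\]
where the case $m=0$ is read off from the momentum of $\psi$. For $\phi=\iota f'$, with $f,f'$ of the same weight, we obtain
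\begin{align*}
\Bigl(\phi\Big|\sum_ml_{-m}E_m\psi\Bigr)
&=\sum_{m\geq0}(l_m\phi|E_m\psi)+\sum_{m>0}(\phi|E_{-m}l_m\psi)\\
&=-\Bigl(f'\Big|\sum_{m\geq0}\omega\md{-m}E_mf+\sum_{m>0}E_{-m}\omega\md mf\Bigr).
\end{align*}
By \ref{Cylinder}(ii), the operator applied to $f$ in the last line is $(L_{-2}e^\gamma+\frac12De^\gamma)\md0$. By \ref{Cylinder}(iii) it equals $(L_{-2}e^\gamma)\md0$.
\end{proof}

\subsubsection{}\label{Rho}
We extend elements of $O(\Lambda_\C)$ to $\hat\Lambda_\C$ by the identity on $k$ and $l$. For $h\in\Lambda_\C$ define $N_h,J\in\mathfrak{so}(\hat\Lambda_\C)$ by
\[
N_h(p)=(p,k)h-(p,h)k,\qquad Jl=l,\quad Jk=-k,\quad J\Lambda=0 .
\]
If $(h,v)=0$, then $N_h$ acts on $\g_v$. In that case $h_1$ acts on $\bar V_v$, because $[h_1,D]=h_0$.

Let $\delta=(0,0,1)$ and $v_0=(1,0,1)$ be the Mukai vectors of a point and of $\cO_S$. Put $v_n=v_0-n\delta$. Then $(v_n,\delta)=1$ and $(v_n,v_n)=2-2n$.

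\begin{theorem}
There is a unique $\Lambda$-graded homomorphism of Lie algebras $\rho:\g\to\bar V$ with $T(x)=\rho(x)\md0$. For $v\neq0$ and $x\in\g_v$ it satisfies
\begin{enumerate}
\item[(i)] $\rho(gx)=g\rho(x)$ for $g\in O(\Lambda_\C)$ with $gv\in\Lambda$;
\item[(ii)] $\rho(N_hx)=-h_1\rho(x)$ for $h\in\Lambda_\C$ with $(h,v)=0$;
\item[(iii)] $\rho(Jx)=(L_0-1)\rho(x)$.
\end{enumerate}
\end{theorem}

\begin{proof}
By \ref{Cylinder}, the elements $x$ for which $\rho(x)$ exists form a subalgebra, on which $\rho$ is unique and is a homomorphism. By \ref{Massless} this subalgebra contains $e^{v_0}$ and all $\g_{m\delta}$, including $\g_0$. By \ref{DDF}, applied with $\gamma=\delta$ and $q=v_0$, it contains every $\g_{v_n}$.

To reach the other roots we use complex momenta. Let $x\in\mathcal P_v$ and $y\in V_v$, and let $\beta\in\Lambda_\C$ satisfy $(\beta,v)\in\Z$. Omitting the sign $\epsilon$ as in \ref{LatticeVA}, formula \eqref{DefT} and the definition of $y\md0$ give two maps $V_\beta\to V_{\beta+v}$. We regard them as operators $T_\beta(x)$ and $O_\beta(y)$ on $F$. Say that $y$ \emph{represents} $x$ if they agree for all such $\beta$. This relation is equivariant under $O(\Lambda_\C)$.

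On a hyperplane $(\beta,v)=j$ the matrix entries of both operators are polynomial in $\beta$, since $\beta$ enters only through zero modes. For $v=v_n$ the lattice points are Zariski dense in each such hyperplane. So each $x\in\mathcal P_{v_n}$ is represented by $\rho(x)$. Every nonzero $v$ with $\g_v\neq0$ is conjugate under $O(\Lambda_\C)$ to some $v_n$. Hence $\rho(x)$ exists and represents $x$ for all such $v$, and (i) holds.

For (ii), put $g=\exp N_h$. Then $g\hat\beta=\widehat{\beta+h}$, and $ga=a-(a,h)k$ for $a\in\Lambda_\C$. For $m\neq0$ we have $k_{-1}e^{mk}\in D\hat V$, so $g$ commutes with $A^a_m$. Therefore $g\iota(fe^\beta)=\iota(fe^{\beta+h})$ for $f\in F$, and
\[
T_{\beta+h}(gx)=T_\beta(x).
\]
On the other side, replacing $\beta$ by $\beta+h$ adds $(a,h)z^{-1}$ to each $a(z)$ in \eqref{Fields}. So it replaces $o_0(y)$ by $o_0(e^{\mathsf h}y)$, where $\mathsf h=\sum_{n>0}(-1)^{n-1}h_n/n$. By \eqref{Huang},
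\[
Rh_1R^{-1}=\Res_z\log(1+z)\,h(z)=\mathsf h .
\]
Thus $O_{\beta+h}(y)=O_\beta(e^{h_1}y)$. It follows that $\rho(gx)=e^{-h_1}\rho(x)$. Replacing $h$ by $th$ and differentiating gives (ii).

Finally, $J$ and $L_0-1$ are derivations of $\g$ and $\bar V$. Statement (iii) holds on $e^{v_0}$ and on $\g_{m\delta}$ by \ref{Massless}. So it holds on $\g_{v_n}$, and in general by (i).
\end{proof}

\section{Extension product}\label{SecExt}

\subsection{Families and their classes}

\subsubsection{}\label{Moduli}
Let $v\in\Lambda$ be primitive and algebraic, with $(v,v)\leq2$. One of $\pm v$ is effective in the sense of \cite[Definition 1.1]{Mar08}. Suppose a generic polarization is given, for which all Gieseker semistable sheaves with this effective Mukai vector are stable. Such polarizations exist except possibly when $v=(0,c,0)$. The moduli space of these sheaves is smooth, connected and projective, of dimension $2-(v,v)$ \cite{Yos,Mar08}. We shift all the sheaves by a fixed integer so that their Mukai vector is $v$, and call the result a \emph{smooth moduli space} $M_v$.

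Take two moduli spaces of sheaves with different Mukai vectors and the same polarization. By stability and purity they can be ordered so that $\Hom(B,A)=0$ for all $A$ in the first and $B$ in the second. By Serre duality, each of $\Ext^i(B,A)$, $\Ext^i(A,B[-1])$ and $\Ext^i(A[1],B)$ then vanishes for $i\neq1,2$. This proves the claim about admissible pairs in \ref{IntroProduct}.

\subsubsection{}\label{Tau}
A \emph{family} with Mukai vector $v$ over a projective scheme $X$ is a perfect complex $\cE$ on $X\times S$ whose fibers have Mukai vector $v$. Write
\[
u=\ch(\cE)\sqrt{\td_S}=\sum_{j\geq0}u^{(j)},\qquad
u^{(j)}\in H^{2j}(X)\otimes\Lambda_\C,\quad u^{(0)}=v .
\]
Taking oscillators in the second tensor factor, put
\[
\ee(u)=\exp\Bigl(\sum_{j>0}(j-1)!\,u^{(j)}_{-j}\Bigr)e^v\ \in\ H^*(X)\otimes V_v .
\]
For $j\geq0$ and $c\in H^2(X)$ one has
\begin{equation}\label{Coherent}
a_j\,\ee(u)=j!\,(a,u^{(j)})\,\ee(u),\qquad \ee(e^cu)=e^{cD}\ee(u).
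\end{equation}
The second formula follows from $[D,a_{-j}]=ja_{-j-1}$ and $De^v=v_{-1}e^v$.

For $\alpha\in H_*(X)$ let $\tau_\cE(\alpha)\in\bar V_v$ be the class of $\int_\alpha\ee(u)$. It does not change when $u$ is replaced by $e^cu$.

By \eqref{Coherent}, the graded dual of $V_v$ is the ring of polynomials $\Phi$ in the variables $(a,u^{(j)})$, $j>0$. The annihilator of $DV_v$ consists of the $\Phi$ that are invariant under $u\mapsto e^cu$. Thus $\tau_\cE(\alpha)$ records exactly the integrals that occur in \eqref{Product}.

For $X=M_v$ and its universal family we write $\tau(\xi)=\tau_\cE(\xi\cap[M_v])$. If $M_v$ is not fine, we use a twisted universal family. Its rational Chern character is again defined up to a factor $e^c$ \cite[\S3]{Mar02}. The computations below remain valid. Indeed, they can be checked after pull-back to Brauer--Severi varieties that remove the twist, and this pull-back is injective on cohomology.

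\subsection{Brackets and extensions}

\subsubsection{}\label{OPE}
For a $K$-theory class $K$ put $c_z(K)=\sum_iz^{\rk K-i}c_i(K)$. Let $\cE$ and $\cE'$ be families over $X$ and $X'$, with classes $u,u'$ and Mukai vectors $v,w$. Let $K=\RHom(\cE',\cE)$, taken along the fibers $S$, be the resulting complex on $X\times X'$.

\begin{proposition}[cf. \cite{Joy,Gro}]
One has
\[
Y(\ee(u),z)\,\ee(u')=\epsilon(v,w)\,c_z(K)\,\ee(e^zu+u').
\]
\end{proposition}

\begin{proof}
Put $\varphi_a(z)=a_0\log z-\sum_{n>0}a_nz^{-n}/n$. By \eqref{Fields}, the annihilation part of $Y(\ee(u),z)$ is $\exp\sum_{i\geq0}\partial_z^i\varphi_{u^{(i)}}(z)$. The creation part is multiplication by $e^{zD}\ee(u)=\ee(e^zu)$.

By \eqref{Coherent}, $\varphi_a(z)$ acts on $\ee(u')$ by $\sum_{j\geq0}(a,u'^{(j)})(-\partial_z)^j\log z$. The Riemann--Roch theorem gives
\[
\ch_n(K)=\sum_{i+j=n}(-1)^j(u^{(i)},u'^{(j)}).
\]
So the annihilation part acts by $\exp\sum_n\ch_n(K)\partial_z^n\log z$. In terms of Chern roots $x_i$ this is $\prod(z+x_i)=c_z(K)$.
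\end{proof}

\subsubsection{}\label{Extensions}
Now let $(M_v,M_w)$ be admissible, with universal families $\cE$ and $\cE'$. Then $K$ is represented by a complex of vector bundles $K^1\to K^2$ in degrees $1$ and $2$. Let $\mathbb P(K^1)$ be the bundle of lines in $K^1$. The scheme $P$ of \ref{IntroProduct} is the zero scheme of the induced section of $K^2(1)$. The class $[P]^{\vir}$ is the localized top Chern class. It is the fundamental class when $P$ has the expected dimension.

On $P$ the inclusion $\cO(-1)\to K^1$ defines a class in $H^1(P,K(1))$. This gives a triangle
\[
\cE(1)\longrightarrow\cG\longrightarrow\cE'\longrightarrow\cE(1)[1]
\]
on $P\times S$, which is the universal extension.

\begin{proposition}
For $\xi\in H^*(M_v)$ and $\eta\in H^*(M_w)$,
\[
[\tau(\xi),\tau(\eta)]=\epsilon(v,w)\,\tau_\cG\bigl(\xi\eta\cap[P]^{\vir}\bigr).
\]
\end{proposition}

\begin{proof}
Let $z=c_1(\cO(1))$. The class of $\cG$ is $e^zu+u'$, and $[P]^{\vir}$ pushes forward to $c_z(K^2)$ on $\mathbb P(K^1)$. A polynomial $f(z)$ pushes forward from $\mathbb P(K^1)$ to the coefficient of $z^{-1}$ in $f(z)/c_z(K^1)$. Since $c_z(K)=c_z(K^2)/c_z(K^1)$, we get
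\[
\int_{[P]^{\vir}}\xi\eta\,\ee(e^zu+u')=\int_{M_v\times M_w}\xi\eta\,\Res_zc_z(K)\,\ee(e^zu+u').
\]
Now apply \ref{OPE}.
\end{proof}

\section{Root spaces and moduli spaces}\label{SecModuli}

\subsection{The surface}

\subsubsection{}\label{Surface}
We have $M_\delta=S$, and the universal family is the structure sheaf $\cO_\Delta$ of the diagonal.

\begin{proposition}
For $h\in H^2(S)$ the following equalities hold in $\bar V_\delta$:
\[
\tau(\pt)=\rho(k_{-1}e^\delta),\qquad
\tau(h)=\rho(h_{-1}e^\delta),\qquad
\tau(1)=\rho(l_{-1}e^\delta).
\]
In particular $\tau H^*(M_{\pm\delta})=\rho(\g_{\pm\delta})$.
\end{proposition}

\begin{proof}
Let $\sigma=(1,0,0)\in\Lambda$. Let $h^i$ be a basis of $H^2(S)$ that is orthonormal for the intersection form, so $(h^i,h^i)=-1$. Since $\td_S=1+2\,\pt$, we have $\ch(\cO_\Delta)=[\Delta]-2\,\pt\otimes\pt$. Hence
\[
u=1\otimes\delta+\sum_ih^i\otimes h^i+\pt\otimes(\sigma-\delta).
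\]
So $\tau(\pt)=e^\delta$, $\tau(h)=h_{-1}e^\delta$, and $\tau(1)$ is the class of
\[
\Bigl(\tfrac12\sum_i(h^i_{-1})^2+\sigma_{-2}-\delta_{-2}\Bigr)e^\delta .
\]
On the other hand,
\[
L_{-2}e^\delta=\Bigl(-\tfrac12\sum_i(h^i_{-1})^2+\sigma_{-1}\delta_{-1}+\delta_{-2}\Bigr)e^\delta .
\]
The sum of these two vectors is $D(\sigma_{-1}e^\delta)$. Thus $\tau(1)=-L_{-2}e^\delta$ in $\bar V$, and the equalities follow from \ref{Massless}. For $-\delta$ apply \ref{Rho}(i) with $g=-1$.
\end{proof}

\subsection{Hilbert schemes}

\subsubsection{}\label{HilbFacts}
We have $M_{v_n}=S^{[n]}$, with the universal ideal sheaf $\mathcal I$. We use four known facts.
\begin{enumerate}
\item[(1)] $\dim H^*(S^{[n]})=p_{24}(n)$ \cite{Got}.
\item[(2)] The K\"unneth components of $\ch(\mathcal I)$ generate the ring $H^*(S^{[n]})$ \cite{Mar02}.
\item[(3)] $\operatorname{Proj}\operatorname{Sym}\mathcal I$ is the nested Hilbert scheme $S^{[n,n+1]}$, which is a variety of dimension $2n+2$ \cite{ES,Lehn}. As a correspondence it defines Nakajima's operators $\mathfrak q_1(\alpha):H^*(S^{[n]})\to H^*(S^{[n+1]})$ for $\alpha\in H^*(S)$.
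\item[(4)] The space $\bigoplus_nH^*(S^{[n]})$ is generated from $1\in H^*(S^{[0]})$ by the $\mathfrak q_1(\alpha)$ and by multiplication $\mathfrak d$ with $c_1(\cO^{[n]})$. This follows from \cite{Nak97,Groj} and Lehn's relation $[[\mathfrak d,\mathfrak q_1(\alpha)],\mathfrak q_m(\beta)]=-m\,\mathfrak q_{m+1}(\alpha\beta)$ for $m>0$ \cite[Theorem 3.10]{Lehn}.
\end{enumerate}

\subsubsection{}\label{Hilb}
For any $M_v$ and $h\perp v$ put $\theta(h)=(h,u^{(1)})\in H^2(M_v)$. By \eqref{Coherent},
\begin{equation}\label{Cup}
\tau(\theta(h)\,\xi)=h_1\tau(\xi).
\end{equation}

\begin{proposition}
The maps $\rho:\g_{v_n}\to\bar V$ and $\tau:H^*(S^{[n]})\to\bar V$ are injective and have the same image.
\end{proposition}

\begin{proof}
Let $\mathcal H\subset\bigoplus_nH^*(S^{[n]})$ be the preimage of $\rho(\g)$ under $\tau$. It contains $1\in H^*(S^{[0]})$, whose class is $e^{v_0}=\rho(e^{v_0})$.

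Realize $M_{-\delta}$ by the family $\cO_\Delta[-1]$. The pair $(M_{-\delta},S^{[n]})$ is admissible. Its scheme $P$ is $\operatorname{Proj}\operatorname{Sym}\mathcal I$, which has the expected dimension by (3). The fibers of $\cG$ are the kernels of the surjections $I\to\cO_s$, $s\in S$. So \ref{Extensions} gives
\[
\tau(\mathfrak q_1(\alpha)\xi)=\pm[\tau(\alpha),\tau(\xi)].
\]
Since $\rho(\g)$ is a Lie algebra, \ref{Surface} shows that $\mathfrak q_1(\alpha)$ preserves $\mathcal H$.

As $c_1(\mathcal I)=0$, we have $(\delta,u^{(1)})=0$. By Riemann--Roch, $(v_0,u^{(1)})=-c_1(\cO^{[n]})$. Hence $c_1(\cO^{[n]})=\theta(h)$ for $h=(2-n)\delta-v_0$, and this $h$ is orthogonal to $v_n$. By \eqref{Cup} and \ref{Rho}(ii), the operator $\mathfrak d$ preserves $\mathcal H$. Now (4) gives
\begin{equation}\label{Inclusion}
\tau H^*(S^{[n]})\subset\rho(\g_{v_n}).
\end{equation}

Next let $\xi\neq0$ and put $x=\int\xi\,\ee(u)\in V_{v_n}$. By (2) and Poincar\'e duality, $x\neq0$. By \eqref{Coherent}, $\delta_1x=0$. Suppose that $x=Dy$, and take the largest $r\geq0$ with $\delta_1^ry\neq0$. Since $[\delta_1,D]=1$ on $V_{v_n}$, we get $\delta_1^{r+1}x=(r+1)\delta_1^ry\neq0$, a contradiction. So $\tau$ is injective.

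By (1) and \ref{Physical}, both $H^*(S^{[n]})$ and $\g_{v_n}$ have dimension $p_{24}(n)$. Therefore \eqref{Inclusion} is an equality and $\rho$ is injective on $\g_{v_n}$.
\end{proof}

\subsection{General moduli space}

\subsubsection{}\label{Markman}
We need two results of Markman.

\begin{theorem}[{\cite[Theorem 1.2]{Mar08}, \cite[Theorem 1 and \S3]{Mar02}}]
\leavevmode
\begin{enumerate}
\item[(i)] Let $M_v$ and $M_{v'}$ be smooth moduli spaces with universal classes $u$ and $u'$. Let $g$ be an isometry of $\Lambda$ with $gv=v'$. Then there are a graded ring isomorphism $\gamma:H^*(M_v)\to H^*(M_{v'})$ and a class $c\in H^2(M_{v'})$ with $(\gamma\otimes g)u=e^cu'$.
\item[(ii)] Let $m=\dim M_v$, and let $K=-\RHom(\cE',\cE)$ be formed from two universal families on $M_v\times M_v$. Then $c_{m-1}(K)=0$, and $c_m(K)$ is the class of the diagonal.
\end{enumerate}
\end{theorem}

Since $\rk K=m-2$, statement (ii) persists when either universal class is multiplied by a factor $e^c$.

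\subsubsection{}\label{Main}
\begin{theorem}
For every smooth moduli space $M_v$, the maps $\rho:\g_v\to\bar V$ and $\tau:H^*(M_v)\to\bar V$ are injective and have the same image.
\end{theorem}

\begin{proof}
The group $O(\Lambda)$ is transitive on primitive vectors of a given norm. Choose $g\in O(\Lambda)$ with $gv_n=v$, and let $\gamma$ be as in \ref{Markman}(i). It multiplies the integration map by a nonzero constant. So $\tau\gamma$ is a nonzero multiple of $g\tau$. Also $\rho g=g\rho$ by \ref{Rho}(i). The theorem follows from \ref{Hilb}.
\end{proof}

We define $\Xi=\tau^{-1}\rho:\g_v\to H^*(M_v)$.

\subsubsection{Proof of parts (a) and (b) of Theorem \ref{IntroProduct}}
Let $\xi=\Xi x$ and $\eta=\Xi y$. By \ref{Tau}, equation \eqref{Product} says that $\tau(\xi*\eta)=\tau_\cG(\xi\eta\cap[P]^{\vir})$. By \ref{Extensions} and \ref{Rho}, the right side equals
\[
\epsilon(v,w)\,[\rho x,\rho y]=\epsilon(v,w)\,\rho[x,y].
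\]
By \ref{Main} there is a unique solution, namely $\epsilon(v,w)\,\Xi[x,y]$.

For the remaining claims let $M_s$ be any smooth moduli space, of dimension $m$, with universal family $\cE$. Let $\cG$ be any family with Mukai vector $s$ over a scheme $X$. Choose a rational algebraic class $a$ with $(a,s)=1$. Normalize the classes $u$ of $\cG$ and $u'$ of $\cE$ by factors $e^c$, so that $(a,u^{(1)})=(a,u'^{(1)})=0$. Compute the Chern classes of $K=-\RHom(\cE,\cG)$ with this normalization.

Let $\lambda$ be the functional on $\bar V_0$ that sends $b_{-1}\mathbf 1$ to $(a,b)$ and kills all other weights. The component of weight one of $\ee(e^zu-u')$ is $(zs+u^{(1)}-u'^{(1)})_{-1}\mathbf 1$, on which $\lambda$ takes the value $z$. Since $\rk K=m-2$, Proposition \ref{OPE} gives
\begin{equation}\label{Pairing}
\lambda\bigl[\tau_\cG(\alpha),\tau(\zeta)\bigr]
=\epsilon(s,-s)\int_{\alpha\times[M_s]}\zeta\,c_m(K)
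\end{equation}
for $\alpha\in H_*(X)$ and $\zeta\in H^*(M_{-s})$.

Take first $X=M_s$ and $\alpha=\xi\cap[M_s]$. By \ref{Markman}(ii) the integral is $\int\xi\zeta$. Since $[\g_s,\g_{-s}]\subset\C s$ and $\lambda\rho(s)=1$, this proves (b).

The left side of \eqref{Pairing} depends on $\cG$ and $\alpha$ only through $\tau_\cG(\alpha)$. Comparing $X=M_{v+w}$ with $X=P$, we get
\[
\int_{M_{v+w}}(\xi*\eta)\,\zeta=\int_{[P]^{\vir}\times[M_{v+w}]}\xi\,\eta\,\zeta\,c_m(K).
\]
So $*$ is induced by the push-forward of $c_m(K)\cap([P]^{\vir}\times[M_{v+w}])$ to $M_v\times M_w\times M_{v+w}$. This is an algebraic cycle with rational coefficients, which completes (a). \qed

\section{Fine structure of the root spaces}

\setcounter{subsection}{1}
\setcounter{subsubsection}{0}

\subsubsection{Proof of part (c) of Theorem \ref{IntroProduct}}
Let $(v,v)=2-2n<0$. The map $\theta$ identifies $v^\perp\subset\Lambda_\C$ with $H^2(M_v)$ \cite{Yos}. The classes with the hard Lefschetz property are the $\theta(h)$ with $(h,h)\neq0$. The Lie algebra of \cite{LL,Ver} is generated by their $\mathfrak{sl}_2$-triples.

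By \eqref{Cup} and \ref{Rho}(ii), $\Xi$ carries $-N_h$ to the cup product with $\theta(h)$. The space $\tau H^{2i}(M_v)$ has weight $1+n-i$. So by \ref{Rho}(iii), $\Xi$ carries $-2J$ to the grading operator, which is $2i-2n$ on $H^{2i}$.

If $(h,h)\neq0$, then $-N_h$ and $-2J$ are completed to an $\mathfrak{sl}_2$-triple by a multiple of $p\mapsto(p,l)h-(p,h)l$. The third member of a triple is unique, so $\Xi$ carries this element to the dual Lefschetz operator. These triples generate the stabilizer of $v$ in $\mathfrak{so}(\hat\Lambda_\C)$. \qed

\subsubsection{}
The bracket $\g_v\otimes\g_w\to\g_{v+w}$ is equivariant under the common stabilizer of $v$ and $w$. This gives a statement about moduli spaces alone.

\begin{corollary}
In the situation of Theorem \ref{IntroProduct}(a), suppose that the three moduli spaces have dimension at least four. Let $h\perp v,w$ and $(h,h)\neq0$, and let $f_h$ denote the dual Lefschetz operator of $\theta(h)$ on each space. Then
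\[
f_h(\xi*\eta)=f_h\xi*\eta+\xi*f_h\eta .
\]
\end{corollary}

\subsubsection{Example}
Let $(v,v)=2-2n$ with $n>0$. The vectors $k_{-1}^ne^v$ and $l_{-1}^ne^v$ lie in $\mathcal P_v$. As in \ref{Massless}, $\rho(k_{-1}^ne^v)=e^v$, so $\Xi(k_{-1}^ne^v)=\pt$. By \eqref{Fields},
\[
[l_{-1}^ne^v,k_{-1}^ne^{-v}]=\epsilon(v,-v)\,n!\,v .
\]
So part (b) and \ref{Rho}(iii) give $\Xi(l_{-1}^ne^v)=n!\in H^0(M_v)$. Now $\exp(N_h)\,l=l+h-\frac12(h,h)k$. Taking the coefficient of $k_{-1}^n$ in the $n$-th power, we find
\[
\int_{M_v}\theta(h)^{2n}=\frac{(2n)!}{2^nn!}\bigl(-(h,h)\bigr)^n .
\]
This is the Fujiki relation, with its known constant.

\subsubsection{}\label{NonPrimitive}
We turn to the roots that have no smooth projective moduli space because they are divisible.

\begin{proposition}
Let $v\neq0$ be algebraic and not primitive, with $(v,v)\leq2$. Then $\rho$ is injective on $\g_v$. There is an admissible pair of smooth moduli spaces, with Mukai vectors adding up to $v$, such that $\rho(\g_v)$ is the set of classes $\tau_\cG(\xi\eta\cap[P]^{\vir})$. One of the two spaces consists of a single shifted line bundle.
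\end{proposition}

\begin{proof}
Injectivity follows from \ref{Hilb} and \ref{Rho}(i).

Write $v=(r,c,s)$. We look for $w=\pm v(\mathcal L)$, with $\mathcal L$ a line bundle, such that $(v,w)>0$ and $v-w$ is primitive of nonzero rank. If $r=0$, choose $\mathcal L$ with $s\neq c\cdot c_1(\mathcal L)$, and then choose the sign. If $r\geq2$, take $w=v(\mathcal L)$ with
\[
c_1(\mathcal L)=c-H+t(r-1)H,
\]
where $H$ is primitive and ample and $t\gg0$. If $r\leq-2$, change the signs of $v$ and $w$.

The space $\bigoplus_j\g_{v+jw}$ is a finite dimensional module over the $\mathfrak{sl}_2$ generated by $e^{\pm w}$. Its subspace $\g_v$ has positive weight. Hence $\g_v=[e^w,\g_{v-w}]$. Now apply \ref{Moduli}, \ref{Extensions} and \ref{Main} to $M_w$ and $M_{v-w}$.
\end{proof}

\subsubsection{}
The next statement places a part of the fake monster Lie algebra in this geometry.

\begin{proposition}
Let $N\subset\Lambda$ be a sublattice with an isometric embedding into $II_{25,1}$. Then $\bigoplus_{v\in N}\g_v$ is isomorphic to the part of the fake monster Lie algebra with degrees in $N$.
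\end{proposition}

\begin{proof}
By Witt's theorem the embedding extends to an isometry $\hat\Lambda_\C\to II_{25,1}\otimes\C$. The two cocycles have the same commutator on $N$, so they differ there by a coboundary. Hence the vertex subalgebras with momenta in $N$ are isomorphic, compatibly with the Virasoro vectors and with the radicals.
\end{proof}

\subsubsection{}\label{Affine}
Finally we return to tame quivers. Let $C_1,\dots,C_r\subset S$ be smooth rational curves whose dual graph is a connected Dynkin graph. Let $Q$ be an orientation of the extended graph, with vertex set $I=\{0,\dots,r\}$ and first imaginary root $\sum d_i\,i$. The assignment
\[
i\mapsto v(\cO_{C_i}(-1))=(0,C_i,0)\quad(i>0),\qquad 0\mapsto\delta-\sum_{i>0}d_i\,(0,C_i,0)
\]
embeds $\Z[I]$ isometrically in $\Lambda$. It sends the first imaginary root to the class $\delta$ of a point. After changing the signs of some vectors $e^\alpha$, we may assume that the cocycle on $\Z[I]$ is the Euler cocycle of $Q$.

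Put $h(n)=h_{-1}e^{n\delta}$ for $h\in\C[I]/\C\delta$ and $n>0$. For positive real roots $\alpha$ and $\beta$, formula \eqref{Fields} gives
\[
[e^\alpha,e^\beta]=
\begin{cases}
\epsilon(\alpha,\beta)\,e^{\alpha+\beta}&\text{if $\alpha+\beta$ is a real root},\\
\epsilon(\alpha,\beta)\,\alpha(n)&\text{if $\alpha+\beta=n\delta$},\\
0&\text{otherwise},
\end{cases}
\]
together with $[h(n),e^\alpha]=\epsilon(n\delta,\alpha)(h,\alpha)e^{\alpha+n\delta}$ and $[h(n),h'(m)]=0$. These are the brackets that define the Lie algebra $\mathfrak n^\epsilon(Q)$ of \cite{FMV}. So $\mathfrak n^\epsilon(Q)$ is a subalgebra of $\g$. By \ref{Surface}, $\Xi$ identifies its first imaginary root space with the span of the classes $[C_i]$ in $H^*(M_\delta)=H^*(S)$.

\begin{thebibliography}{DHKSV}

\bibitem[B1]{Bor86} R. Borcherds, \emph{Vertex algebras, Kac--Moody algebras, and the Monster}, Proc. Nat. Acad. Sci. USA \textbf{83} (1986).

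\bibitem[B2]{Bor92} R. Borcherds, \emph{Monstrous moonshine and monstrous Lie superalgebras}, Invent. Math. \textbf{109} (1992).

\bibitem[DHKSV]{DHKSV} B. Davison, L. Hennecart, T. Kinjo, O. Schiffmann, E. Vasserot, \emph{Hecke operators on symplectic surfaces and $\chi$-independence}, arXiv:2607.01355.

\bibitem[DHS]{DHS} B. Davison, L. Hennecart, S. Schlegel Mejia, \emph{BPS algebras and generalised Kac--Moody algebras from 2-Calabi--Yau categories}, arXiv:2303.12592.

\bibitem[De]{DeH} S. DeHority, \emph{Affinizations of Lorentzian Kac--Moody algebras and Hilbert schemes of points on K3 surfaces}, arXiv:2007.04953.

\bibitem[DDF]{DDF} E. Del Giudice, P. Di Vecchia, S. Fubini, \emph{General properties of the dual resonance model}, Ann. Physics \textbf{70} (1972).

\bibitem[Dr]{DS} T. Driscoll-Spittler, \emph{Vertex operator expressions for Lie algebras of physical states}, arXiv:2408.07597.

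\bibitem[ES]{ES} G. Ellingsrud, S. A. Str\o mme, \emph{An intersection number for the punctual Hilbert scheme of a surface}, Trans. Amer. Math. Soc. \textbf{350} (1998).

\bibitem[FB]{FBZ} E. Frenkel, D. Ben-Zvi, \emph{Vertex algebras and algebraic curves}, 2nd ed., Amer. Math. Soc., 2004.

\bibitem[F]{Fre} I. Frenkel, \emph{Representations of Kac--Moody algebras and dual resonance models}, Lectures in Appl. Math. \textbf{21}, Amer. Math. Soc., 1985.

\bibitem[FK]{FK} I. Frenkel, V. Kac, \emph{Basic representations of affine Lie algebras and dual resonance models}, Invent. Math. \textbf{62} (1980).

\bibitem[FMV1]{FMV} I. Frenkel, A. Malkin, M. Vybornov, \emph{Affine Lie algebras and tame quivers}, Selecta Math. \textbf{7} (2001); arXiv:math/0005119.

\bibitem[FMV2]{FMV2} I. Frenkel, A. Malkin, M. Vybornov, \emph{Quiver varieties, affine Lie algebras, algebras of BPS states, and semicanonical basis}, in: Algebraic combinatorics and quantum groups, World Scientific, 2003.

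\bibitem[GGRT]{GGRT} P. Goddard, J. Goldstone, C. Rebbi, C. Thorn, \emph{Quantum dynamics of a massless relativistic string}, Nuclear Phys. B \textbf{56} (1973).

\bibitem[GT]{GT} P. Goddard, C. Thorn, \emph{Compatibility of the dual Pomeron with unitarity and the absence of ghosts in the dual resonance model}, Phys. Lett. B \textbf{40} (1972).

\bibitem[G\"o]{Got} L. G\"ottsche, \emph{The Betti numbers of the Hilbert scheme of points on a smooth projective surface}, Math. Ann. \textbf{286} (1990).

\bibitem[Gj]{Groj} I. Grojnowski, \emph{Instantons and affine algebras I}, Math. Res. Lett. \textbf{3} (1996).

\bibitem[Gs]{Gro} J. Gross, \emph{The homology of moduli stacks of complexes}, arXiv:1907.03269.

\bibitem[HM]{HM} J. Harvey, G. Moore, \emph{On the algebras of BPS states}, Comm. Math. Phys. \textbf{197} (1998); arXiv:hep-th/9609017.

\bibitem[J]{Joy} D. Joyce, \emph{Ringel--Hall style vertex algebra and Lie algebra structures on the homology of moduli spaces}, preprint, 2018.

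\bibitem[L]{Lehn} M. Lehn, \emph{Chern classes of tautological sheaves on Hilbert schemes of points on surfaces}, Invent. Math. \textbf{136} (1999).

\bibitem[LL]{LL} E. Looijenga, V. Lunts, \emph{A Lie algebra attached to a projective variety}, Invent. Math. \textbf{129} (1997).

\bibitem[M1]{Mar02} E. Markman, \emph{Generators of the cohomology ring of moduli spaces of sheaves on symplectic surfaces}, J. Reine Angew. Math. \textbf{544} (2002).

\bibitem[M2]{Mar08} E. Markman, \emph{On the monodromy of moduli spaces of sheaves on K3 surfaces}, J. Algebraic Geom. \textbf{17} (2008); arXiv:math/0305042.

\bibitem[N1]{Nak97} H. Nakajima, \emph{Heisenberg algebra and Hilbert schemes of points on projective surfaces}, Ann. of Math. \textbf{145} (1997).

\bibitem[N2]{Nak03} H. Nakajima, \emph{Convolution on homology groups of moduli spaces of sheaves on K3 surfaces}, Contemp. Math. \textbf{322} (2003).

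\bibitem[O]{Ob1} G. Oberdieck, \emph{A Lie algebra action on the Chow ring of the Hilbert scheme of points of a K3 surface}, arXiv:1908.08830.

\bibitem[R]{Rin} C. M. Ringel, \emph{Hall polynomials for the representation-finite hereditary algebras}, Adv. Math. \textbf{84} (1990).

\bibitem[S]{Seg} G. Segal, \emph{Unitary representations of some infinite dimensional groups}, Comm. Math. Phys. \textbf{80} (1981).

\bibitem[V]{Ver} M. Verbitsky, \emph{Cohomology of compact hyperk\"ahler manifolds and its applications}, Geom. Funct. Anal. \textbf{6} (1996).

\bibitem[Y1]{Yos} K. Yoshioka, \emph{Moduli spaces of stable sheaves on abelian surfaces}, Math. Ann. \textbf{321} (2001).

\bibitem[Y2]{Yos10} K. Yoshioka, \emph{An action of a Lie algebra on the homology groups of moduli spaces of stable sheaves}, Adv. Stud. Pure Math. \textbf{58} (2010).

\bibitem[Z]{Zhu} Y. Zhu, \emph{Modular invariance of characters of vertex operator algebras}, J. Amer. Math. Soc. \textbf{9} (1996).

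\end{thebibliography}

\end{document}
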